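# Characteristic $p$ points on every full-dimensional component of Hilbert and unitary eigenvarieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Johansson and Newton proved that, for $F/\mathbb Q$ cyclic, some non-ordinary component of the extended eigenvariety of $\mathrm{GL}_2/F$ has a characteristic $p$ locus of dimension at least $[F:\mathbb Q]$. We prove this for every full-dimensional component, every totally real field $F$ and every prime $p$. We prove the analogous statement for every component of the eigenvariety of a definite unitary group of any rank, which answers a question of Johansson and Newton for these groups. It follows that Langlands functoriality interpolates as soon as it is known in a single algebraic weight.

## 1. Introduction

### 1.1. Previous results

The interpolation theorem of Johansson and Newton [JN2, Thm. 3.2.1] extends a transfer of Hecke eigensystems from a set of points of an extended eigenvariety to its Zariski closure. They note that the only technique known to them for controlling this closure is very Zariski density [JN2, Rem. 3.2.2].

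Their application [JN2, Cor. 4.3.2] concerns $\mathrm{GL}_2/F$ with $F/\mathbb Q$ cyclic. It says that *some* non-ordinary component has a characteristic $p$ locus of dimension at least $[F:\mathbb Q]$. The component is found by base change from a result of Bergdall and Pollack [BP]. An extension to solvable extensions of totally real fields is indicated in [JN2, Rem. 4.3.3].

In [JN1, §1.4] they ask whether *every* irreducible component contains a characteristic $p$ point. To my knowledge, all previous answers covering non-ordinary components concern groups that are products of copies of $\mathrm{GL}_2(\mathbb Q_p)$ at $p$:

- Liu–Wan–Xiao [LWX] treat definite quaternion algebras over $\mathbb Q$.
- Diao–Yao [DY] treat the eigencurve.
- Johansson–Newton [JN3] and Ren–Zhao [RZ] treat Hilbert modular forms when $p$ splits completely.

These proofs rest on an exact match between upper and lower bounds for a Newton polygon. For unitary groups of higher rank, Ye [Ye] obtained bounds of the same order of growth, but they do not match.

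### 1.2. Results

Fix any prime $p$, with $v(p)=1$. Let $E/\mathbb Q_p$ be a finite extension, enlarged when necessary, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. Let $F$ be a totally real field, with no condition on the splitting or ramification of $p$. We consider two cases.

**(H)** The group $\mathrm{GL}_2/F$. Put $n=2$.

**(U)** A totally definite unitary group in $n\ge2$ variables, attached to a CM extension $\tilde F/F$ in which the places above $p$ split. In order to quote the existence of Galois representations, we make the usual assumptions that $\tilde F/F$ is unramified and the group is quasi-split at all finite places.

Let $\mathscr X\to\mathscr W$ be the extended eigenvariety of [JN1] at a neat tame level, formed with all Atkin–Lehner operators at $p$ as in [JN2, §3.4]. Here $\mathscr W=\operatorname{Spa}(\mathbb Z_p[[\Delta\times\mathbb Z_p^d]])^{\rm an}$ with $\Delta$ finite. In case (H), $d\ge[F:\mathbb Q]+1$.

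Let $u$ be the eigenvalue of a controlling operator, and $P(X)$ its Fredholm series. Then $|u|\le1$, and $X=u^{-1}$ defines a finite map from $\mathscr X$ to $\{P=0\}\subset\mathbb A^1_{\mathscr W}$. The ordinary locus $\{|u|=1\}$ is open and closed.

Call a (reduced) irreducible component $\mathscr C$ of $\mathscr X$ **full** if it has dimension $d$. In case (U) every component is full, because the modules of forms are locally projective over $\mathscr W$. In case (H) every component through a cuspidal classical point of small slope is full, by [JN2, Prop. 3.3.2].

A full component $\mathscr C$ has non-empty rigid locus, since $\{P=p=0\}$ has dimension at most $d-1$. Let $C$ be an irreducible component of $\mathscr C^{\rm rig}_E$. It lies over a polydisc $W=\operatorname{Spf}(\Lambda)^{\rm rig}$, where $\Lambda=\mathcal O[[\mathbb Z_p^d]]$. By [Co, Thm. 4.3.2], its image in $W\times\mathbb A^1$ is the zero locus of an irreducible Fredholm factor
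$$P_C=1+a_1X+a_2X^2+\cdots$$
of $P$. Since $|u|\le1$, the $a_N$ lie in $\Lambda$.

**Theorem A.** *Let $\mathscr C$ be any full component.*

1. *We have $\deg(P_C\bmod\varpi)=\deg P_C$ in $\{1,2,\dots,\infty\}$.*
2. *The locus $p=0$ in $\mathscr C$ is non-empty, of pure dimension $d-1$.*

**Theorem B (interpolation from one weight).** *Let $\mathscr C$ be a full component, $\lambda\in\mathscr W$ a dominant algebraic weight, and $h>0$. Let $\Sigma$ be the set of classical points of $\mathscr C$ with $v(u)<h$ whose weight is $\lambda$ times a character of finite order. Then $\Sigma$ is Zariski dense in $\mathscr C$.*

*Consequently, let $\mathscr X_2$ be the eigenvariety of any eigenvariety datum, and let $j,\sigma$ be maps of base spaces and Hecke algebras as in [JN2, Thm. 3.2.1]. If the eigensystems of the points of $\Sigma$ transfer to $\mathscr X_2$ along $j$ and $\sigma$, then this transfer extends to a unique morphism $\mathscr C\to\mathscr X_2$ compatible with $j$ and $\sigma$.*

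In case (H) one may take parallel weight two. The set $\Sigma$ is not Zariski dense in $\mathscr C^{\rm rig}$, since the Sen weights are constant on it. For $\mathrm{GL}_2/\mathbb Q$, the link between characteristic $p$ points and density of weight two points was observed in [JN1, §1.4].

**Corollary C.** *Let $F'$ be a cyclic extension, of any signature, of the totally real field $F$. Let $\mathscr C$ be any non-ordinary full component for $\mathrm{GL}_2/F$. Base change defines a morphism from $\mathscr C$ to the extended eigenvariety of $\mathrm{GL}_2/F'$ of sufficiently small tame level. Every irreducible component containing the image is non-ordinary and has a characteristic $p$ locus of dimension at least $[F':\mathbb Q]$.*

The case $F=\mathbb Q$, for one component $\mathscr C$, gives [JN2, Cor. 4.3.2]. The version of the eigenvariety used there is a finite surjective image of ours [JN2, Rem. 4.3.3].

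We do not assume Leopoldt's conjecture or any hypothesis on residual representations. We do not prove the finer halo decomposition known in the split rank two cases, and Theorems A and B say nothing about components that are not full.

### 1.3. Method

Restrict to a disc in weight space with coordinate $T$, and put $S=v(u)/v(T)$. Near the boundary, a triangulation splits with small denominators on suitable annuli of the Fargues–Fontaine curve. From this we construct analytic functions whose valuation controls $S$ up to bounded error.

The maximum principle then makes the least value of $S$ an approximately concave function of $\epsilon=v(T)$, so it is $O(\log(1/\epsilon))$. On sheets that do not reach characteristic $p$, however, $S$ grows at least like a power of $1/\epsilon$.

Section 2 is a variant of the Tate–Sen estimates of [CC]. The counting bound in §5.3 follows [LWX, JN1, Ye]. Periods were used differently to study properness of eigenvarieties in [DL] and [Zh].

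## 2. A resolvent estimate

Let $K/\mathbb Q_p$ be finite, with $K_\infty=K(\mu_{p^\infty})$ totally ramified over $K$. Let $K_0$ be its maximal unramified subfield, $f=[K_0:\mathbb Q_p]$ and $\Gamma_K=\operatorname{Gal}(K_\infty/K)$. Assume that $E$ contains the conjugates of $K$.

Let $\zeta=(1,\zeta_p,\dots)\in\mathbb C_p^\flat$, and normalize $v^\flat(\zeta-1)=1$. For $r>0$ put
$$v_r\Big(\sum p^j[x_j]\Big)=\inf_j\big(j+r\,v^\flat(x_j)\big).$$
For a compact interval $I\subset(0,\infty)$, let $B_I$ be the completion of $W(\mathcal O_{\mathbb C_p^\flat})[1/(p[\zeta-1])]$ for the $v_r$ with $r\in I$. Define $B_{K,I}\subset B_I$ in the same way from $\widehat K_\infty^\flat$. Write $B_r$ for $B_{[r,r]}$.

We use the following standard facts [FF, Ch. 1]. Each $v_r$ is multiplicative and Galois invariant. The function $r\mapsto v_r(y)$ is concave. Frobenius is a bijection $\varphi:B_{pI}\to B_I$, and $v_r\circ\varphi=v_{pr}$.

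Tensor products carry the tensor product valuation. For a reduced affinoid algebra $A$ and $x\in\operatorname{Sp}A$, let $v_{x,r}$ denote specialization at $x$ followed by $v_r$. The infimum of the $v_{x,r}$ defines the topology of $A\widehat\otimes B_I$. An operator *loses at most* $a$ if it lowers valuations by at most $a$, and *gains* $a$ if it raises them by at least $a$.

**Lemma 2.1.** *There are $\gamma\in\Gamma_K$ with $\chi_{\rm cyc}(\gamma)=1+p^s$, $s\ge2$, and constants $c_0,\theta_0>0$, depending only on $K$, with the following property.*

*Let $\mu\in A$, and suppose that $\theta(x)=v(\mu(x)-1)$ lies in $[\theta_1,\theta_2]\subset(0,\theta_0)$ for all $x$. Let $I$ be disjoint from $p^{\mathbb Z}[\theta_1,\theta_2]$. Then $\gamma-\mu$ is bijective on $A\widehat\otimes_{K_0}B_{K,I}$. For all $x$ and all $r\in I$, its inverse loses at most $c_0\theta(x)$ for $v_{x,r}$.*

*Proof.* Choose an integral basis $\beta_i$ of the field $\widehat K_\infty^\flat$ over $\widehat{\mathbb Q}_{p,\infty}^\flat$, meaning a basis with $v^\flat(\beta_i)\ge0$. Put $c=v^\flat(\det(\sigma_j\beta_i))$, where the $\sigma_j$ are the embeddings of this extension. By continuity, choose $\gamma$ of the stated form with $v^\flat(\gamma\beta_i-\beta_i)\ge2c+4$. Choose $\theta_0$ so that $r<p\theta_0$ implies $p^sr<1$ and $(2c+4)r<1$.

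It suffices to treat $A\widehat\otimes_{\mathbb Q_p}B_{K,I}$, of which the space in the statement is an isometric direct factor. Applying a power of $\varphi$, we may assume $I\subset(\theta_2,p\theta_1)$. Thus $\theta(x)<r<p\theta(x)$.

*Step 1: decomposing $B_{\mathbb Q_p,I}$.* Put $q=[\zeta]$ and $\pi_j=q^{1/p^j}-1$. Then $\pi_j$ is a unit with $v_r(\pi_j)=r/p^j$. Let $\mathcal A_j$ be the closure of $A[\pi_j^{\pm1}]$. The union of the $\mathcal A_j$ is dense in $A\widehat\otimes B_{\mathbb Q_p,I}$, because $\widehat{\mathbb Q}_{p,\infty}^\flat$ is the completed perfection of $\mathbb F_p((\zeta-1))$.

The elements $\pi_{j+s}^i\pi_j^l$, for $0\le i<p^s$ and $l\in\mathbb Z$, are orthogonal over $\mathbb Q_p$. For irrational $r$ their valuations are distinct modulo $\mathbb Z$, and the general case follows by continuity. The powers $\pi_{j+s}^i$ and $q^{i/p^{j+s}}$ differ by an invertible integer matrix. Hence
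$$\mathcal A_{j+s}=\bigoplus_{0\le i<p^s}q^{i/p^{j+s}}\mathcal A_j,\tag{2.1}$$
and the projections lose at most $r/p^j$. For $j\geq 1$, the summands with $p\mid i$ add up to $\mathcal A_{j+s-1}$.

*Step 2: inverting on $B_{\mathbb Q_p,I}$.* On the $i$-th summand of (2.1), $\gamma-\mu$ acts by
$$y\longmapsto(q^{i/p^j}-\mu)\,y+q^{i/p^j}(\gamma y-y),\qquad y\in\mathcal A_j.\tag{2.2}$$
For $0<i\le p^s$, the binomial expansion of $q^{i/p^j}-1$ in $\pi_j$ has a single dominant term, of valuation $p^{v(i)-j}r$. Taking $i=p^s$ gives $v_r(\gamma\pi_j/\pi_j-1)=(p^s-1)r/p^j$. So $\gamma-1$ gains $3r/p^j$ on $\mathcal A_j$.

The number $p^{v(i)-j}r$ is either greater than $\theta_2$ throughout $I$ or less than $\theta_1$ throughout $I$. Therefore $q^{i/p^j}-\mu$ is a unit of $\mathcal A_j$, and its inverse loses at most $\min(\theta(x),p^{v(i)-j}r)$. This includes $i=0$.

If $j=0$, or if $p\nmid i$, this loss is at most $r/p^j$. In these cases a geometric series inverts (2.2), with loss at most $r/p^j$.

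It follows that $\gamma-\mu$ is invertible on $\mathcal A_s$ with loss at most $2r$. Passing from $\mathcal A_{j+s-1}$ to $\mathcal A_{j+s}$ increases this bound by at most $r/p^j$. By density, $\gamma-\mu$ is invertible on $A\widehat\otimes B_{\mathbb Q_p,I}$ with loss at most $3r$.

*Step 3: passing to $K$.* We claim that $B_{K,I}=\bigoplus_i[\beta_i]B_{\mathbb Q_p,I}$, with coordinate maps losing at most $cr$. The determinant of $([\sigma_j\beta_i])$ is a unit of valuation $cr$. Cramer's rule therefore gives independence, the bound, and closedness of the span. If $z=\sum z_i\beta_i$, then
$$v_r\Big([z]-\sum[z_i][\beta_i]\Big)\ge v_r([z])+1-cr.$$
Successive approximation shows that the span is dense, proving the claim.

Define $\gamma'(\sum[\beta_i]y_i)=\sum[\beta_i]\gamma y_i$. By Step 2, $(\gamma'-\mu)^{-1}$ loses at most $(c+3)r$. Since $v_r([\gamma\beta_i]-[\beta_i])\ge(2c+4)r$, the operator $\gamma-\gamma'$ gains $(c+4)r$. Another geometric series inverts $\gamma-\mu$, with loss at most $(c+3)r\le p(c+3)\theta(x)$. ∎

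## 3. Normalized slopes and analytic functions

Fix integers $k_i,m_i$ for $1\le i\le n$, with $m_i\ne m_1$ for $i>1$. In this section, implied constants and the meaning of "small" depend only on $K$ and these integers. They do not depend on the representation or on $E$.

Let $Y$ be a reduced rigid space, $T\in\mathcal O(Y)$ a function with $v(T)$ positive and small, and $V$ a rank $n$ family of representations of $G_K$ on $Y$. Suppose that $D_{\rm rig}(V)$ has a triangulation with parameters $\delta_1,\dots,\delta_n$. This means a filtration whose graded pieces are locally isomorphic to the rank one modules $\mathcal R(\delta_i)$ of [KPX, §6.2], with $\delta_1$ giving the submodule. Assume that
$$\delta_i(z)=N(z)^{k_i}(1+T)^{m_i\log N(z)}\qquad(z\in\mathcal O_K^\times,\ N=N_{K/\mathbb Q_p}).\tag{3.1}$$

### 3.1. A period and its dual

Work locally, with $Y=\operatorname{Sp}A$. Put $\phi=\varphi^f$. For $I$ close to $0$, extending scalars in $D_{\rm rig}(V)$ gives a projective $A\widehat\otimes_{K_0}B_{K,I}$-module
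$$D_I(V)\subset V\widehat\otimes_{K_0}B_I.$$
Applying powers of $\phi^{-1}$ defines $D_I(V)$ for all $I$. It is compatible with duals, specialization and shrinking $I$, and it inherits the filtration.

The $i$-th graded piece has a generator on which $\gamma$ acts by
$$\mu_i=(1+p^s)^{k_i}(1+T)^{m_i\log(1+p^s)}.$$
The generator $e$ of the first piece satisfies
$$\gamma e=\mu_1e,\qquad \phi e=\alpha e,\qquad v(\alpha)=v(\delta_1(\varpi_K)),$$
where $\alpha\in A^\times$ and $\varpi_K$ is a uniformizer. The second equation defines $e$ compatibly on all intervals. For $i>1$ we have
$$v(\mu_i/\mu_1-1)=p^{s+v(m_i-m_1)}v(T).$$

Suppose $v(T)$ takes values in $[\epsilon_1,\epsilon_2]$ and $I$ avoids $p^{\mathbb Z}[\epsilon_1,\epsilon_2]$. On the graded pieces of $e^\perp\subset D_I(V^*)$, the operator $\mu_1\gamma-1$ is $(\mu_1/\mu_i)(\gamma-\mu_i/\mu_1)$ with $i>1$. By Lemma 2.1 it is bijective on $e^\perp$. So there is a unique $e^*\in D_I(V^*)$ with
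$$\gamma e^*=\mu_1^{-1}e^*,\qquad\langle e^*,e\rangle=1.$$
Explicitly, for any $y\in D_I(V^*)$ with $\langle y,e\rangle=1$,
$$e^*=y-\big((\mu_1\gamma-1)|_{e^\perp}\big)^{-1}(\mu_1\gamma y-y).\tag{3.2}$$
By uniqueness, $e^*$ is compatible with specialization and with shrinking $I$.

### 3.2. Estimates at a point

Now let $A=L$ be a finite extension of $E$, and put $\tau=v(T)$. A $G_K$-stable lattice in $V$ and its dual define Galois invariant valuations $v_r$ on $V\otimes_{K_0}B_I$ and $V^*\otimes_{K_0}B_I$. Put
$$g(r)=v_r(e),\qquad g^*(r)=v_r(e^*).$$
The function $g$ is concave on $(0,\infty)$, and
$$g(p^fr)=g(r)+v(\alpha).\tag{3.3}$$
The function $g^*$ is concave on each interval $J_j=(p^j\tau,p^{j+1}\tau)$.

**Lemma 3.1.** *For $r\in J_j$ we have $-O(\tau)\le g(r)+g^*(r)\le0$.*

*Proof.* The upper bound follows from $\langle e^*,e\rangle=1$. For the lower bound we may assume, by continuity, that $r$ is irrational.

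Then every non-zero element of $B_{K,r}$ has a unique dominant term $p^a[z]$. So $B_{K,r}$ is a complete field, with the same residue field as $K_0$ and value group contained in $\mathbb Z+r\mathbb Q$. Unramified and Eisenstein extensions of $K_0$ remain so over this field. Hence $\mathcal B=L\otimes_{K_0}B_{K,r}$ is a field on which $v_r$ is multiplicative.

By the overconvergence theorem [CC], $D_{\rm rig}(V)$ has a basis whose transition matrix $M$ to a basis of the lattice is invertible over the integral overconvergent ring. In particular $\liminf_{t\to0}v_t(M^{\pm1})\ge0$. Applying $\phi^{-l}$ with $l$ large gives a basis $(d_a)$ of $D_r(V)$ whose transition matrix and its inverse have $v_r\ge-\tau$.

Write $e=\sum c_ad_a$, and choose $a$ with $v_r(c_a)$ minimal. Then $y=c_a^{-1}d_a^*$ satisfies
$$\langle y,e\rangle=1,\qquad v_r(y)\ge-g(r)-2\tau.$$

Give the graded pieces of $e^\perp$ their subquotient valuations. Each is a line over $\mathcal B$, so its valuation is $v_r$ plus a constant. By Lemma 2.1, the inverse of $\mu_1\gamma-1$ loses $O(\tau)$ on each piece.

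The operator $\mu_1\gamma-1$ itself does not lower valuations. So losses add in an extension: solve in the quotient, lift with arbitrarily small loss, and correct in the subspace. Thus the inverse on $e^\perp$ loses $O(\tau)$. Formula (3.2) now gives $g^*(r)\ge-g(r)-O(\tau)$. ∎

Next we pair $e^*$ and $e$ at different radii. Using coordinates in dual bases of $V^*$ and $V$, put
$$\Theta(r,r')=\sum_a e_a^*\otimes e_a\ \in\ A\widehat\otimes_{K_0}B_r\widehat\otimes_{K_0}B_{r'}.$$
This is independent of the bases and of the scaling of $e$.

**Lemma 3.2.** *Let $\ell_j$ be the affine function agreeing with $g$ at the endpoints of $J_j$. If $r_0,r_1,r_2\in J_j$ and $r_0+r_2=2r_1$, then*
$$v(\Theta(r_1,r_2))=\ell_j(r_2)-\ell_j(r_1)+O(\tau).$$

*Proof.* Concavity gives $g\ge\ell_j$ on $J_j$. By Lemma 3.1, $g$ is within $O(\tau)$ of the convex function $-g^*$. So $g$ exceeds its chord over any compact subinterval of $J_j$ by at most $O(\tau)$. Letting the subinterval exhaust $J_j$ gives
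$$g=\ell_j+O(\tau),\qquad g^*=-\ell_j+O(\tau).$$

Put $c(r)=v(\Theta(r_1,r))$. Then
$$c(r)\ge g^*(r_1)+g(r)\ge\ell_j(r)-\ell_j(r_1)-O(\tau)\qquad(r\in J_j),$$
which gives the lower bound.

The function $c$ is concave: rewriting the finite sum $\Theta$ with orthogonal first factors expresses $c$ as a minimum of concave functions. Also $c(r_1)\le0$, because multiplication does not lower valuations and sends $\Theta(r_1,r_1)$ to $1$. Hence
$$c(r_2)\le2c(r_1)-c(r_0)\le\ell_j(r_1)-\ell_j(r_0)+O(\tau),$$
which is the upper bound. ∎

### 3.3. Families

**Proposition 3.3.** *Suppose that $\frac89\epsilon\le v(T)\le\frac98\epsilon$ on $Y$, with $\epsilon$ small. Put $S_1=v(\delta_1(\varpi_K))/v(T)$. For every $y_0\in Y(E)$ there is $H\in\mathcal O(Y)$ with $H(y_0)=1$ and*
$$\frac{4(p-1)}{\epsilon}\,v(H(y))\ \ge\ S_1(y)-S_1(y_0)-O(1)\qquad\text{for all }y\in Y.$$

*Proof.* Put $(r_0,r_1,r_2)=(\frac54\epsilon,\frac32\epsilon,\frac74\epsilon)$. These radii lie in $(\frac98\epsilon,\frac{8p}9\epsilon)$ for every $p$. For $0\le j<f$, the elements $\Theta_j=\Theta(p^jr_1,p^jr_2)$ are therefore defined locally on $Y$. They are independent of choices, so they glue to analytic functions on $Y$ with values in fixed Banach spaces.

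Apply Lemma 3.2 at a point $y$, with $\tau=v(T(y))$. It gives
$$v(\Theta_j(y))=\frac{\epsilon}{4(p-1)\tau}\big(g(p^{j+1}\tau)-g(p^j\tau)\big)+O(\epsilon).$$
Summing over $j$ and using (3.3),
$$\sum_jv(\Theta_j(y))=\frac{\epsilon}{4(p-1)}S_1(y)+O(\epsilon).$$

By the Hahn–Banach theorem over $E$, choose linear forms $\xi_j$ with $\xi_j(\Theta_j(y_0))=1$ and $v(\xi_j(b))\ge v(b)-v(\Theta_j(y_0))$ for all $b$. The inequality persists after extending scalars. Take $H=\prod_j\xi_j(\Theta_j)$. ∎

## 4. Curves over a weight disc

### 4.1. Tools

Call a tuple of characters $(\delta_i)$ *regular* if no $\delta_i/\delta_j$ with $i\ne j$ is algebraic. A triangulation with regular parameters is strict in the sense of [KPX], by [KPX, Prop. 6.2.8]. We use two published results.

**(BC)** [BC, Lemma 7.8.11]. Let $U$ be a reduced irreducible affinoid with a continuous pseudocharacter of a profinite group, and let $\rho_x$ be the semisimple representation at $x$. After a finite surjective normal cover and a blow-up, the pseudocharacter is the trace of a continuous representation on a vector bundle. Over a dense Zariski open set its fibres are the $\rho_x$. For a curve, no blow-up is needed.

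**(KPX)** [KPX, Cor. 6.3.10 and Thm. 6.3.13]. Let $V$ be a family of representations of $G_K$ on a reduced space $Y$, with $K/\mathbb Q_p$ finite, and let $\delta_i:K^\times\to\mathcal O(Y)^\times$ be continuous characters. Suppose $V_y$ is trianguline with regular parameters $(\delta_{i,y})$ for a Zariski dense set of $y$. Then:

- (a) Every $V_y$ is trianguline, with parameters equal to the $\delta_{i,y}$ up to algebraic characters.
- (b) If $Y$ is a normal affinoid curve, then away from a finite set $D_{\rm rig}(V)$ has a triangulation with parameters $(\delta_i)$.

We also need the maximum principle in the following form.

**Lemma 4.1.** *Let $Y$ be a reduced affinoid of pure dimension one, finite over a product of two closed annuli of positive width. Every $H\in\mathcal O(Y)$ attains its maximum absolute value at a point not lying over the product of the open annuli.*

*Proof.* After taking a power and scaling, assume $|H|_{\sup}=1$. The canonical reduction of $Y$ has pure dimension one, so the reduction of $H$ is non-zero at infinitely many closed points. The product of the open annuli reduces to one point. This point has finitely many preimages, since finite maps have finite reductions [BGR, 6.3.5]. Surjectivity of the reduction map [BGR, 7.1.5] gives the required point. ∎

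### 4.2. The degree does not drop

Let $\mathbb D$ be the open unit disc with coordinate $T$. Let $Q=\sum a_NX^N$ be a Fredholm series over $\mathbb D$ with $a_N\in\mathcal O[[T]]$. Let $Y$ be a reduced rigid space of pure dimension one, with a finite surjective map $(T,u^{-1}):Y\to\{Q=0\}$.

Suppose that $Y$ carries a continuous $n$-dimensional pseudocharacter of a profinite group $\mathcal G$. Suppose also that we are given finitely many $p$-adic fields $F_{\mathfrak p}$, continuous maps $G_{F_{\mathfrak p}}\to\mathcal G$, and continuous characters $\delta_{\mathfrak p,i}:F_{\mathfrak p}^\times\to\mathcal O(Y)^\times$.

**Theorem 4.2.** *Assume the following.*

1. *There are $c,D>0$ such that, for $v(T)$ small and $S\ge0$, the series $Q(T,\cdot)$ has at most $c(1+S)^D$ reciprocal zeros of valuation at most $S\,v(T)$, counted with multiplicity.*
2. *On an open subgroup of $\mathcal O_{F_{\mathfrak p}}^\times$, the $\delta_{\mathfrak p,i}$ have the form (3.1), with $m_1>\dots>m_n$.*
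3. *There are rational numbers $c_{\mathfrak p,i}\ge0$ with $v(u)=\sum_{\mathfrak p,\,i<n}c_{\mathfrak p,i}\,v\big((\delta_{\mathfrak p,1}\cdots\delta_{\mathfrak p,i})(p)\big)$.*
4. *If $\log(1+T(y))\notin\mathbb Q$, then $\rho_y|_{G_{F_{\mathfrak p}}}$ is trianguline with parameters $(\delta_{\mathfrak p,i,y})_i$.*

*Then $\deg(Q\bmod\varpi)=\deg Q$.*

*Proof.* Suppose that $N_0=\deg(Q\bmod\varpi)<\deg Q$. Put $S=v(u)/v(T)$. Throughout, $\epsilon$ is a small positive rational number.

*Step 1: a lower bound.* Let $b$ be the order of vanishing of $a_{N_0}\bmod\varpi$. If $v(T)=\epsilon$, then $v(a_{N_0})=b\epsilon$. All slopes of $Q(T,\cdot)$ are non-negative, so the first $N_0$ are at most $b\epsilon$.

Some $a_N$ with $N>N_0$ is non-zero, and it has only finitely many zeros. So there is a next slope, say $S'\epsilon$. Let $N>N_0$ be the right endpoint of its segment in the Newton polygon. By (1),
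$$v(\varpi)\le v(a_N)\le NS'\epsilon\le c(1+S')^{D+1}\epsilon.$$
Thus $S'>b$ for small $\epsilon$. Define
$$S_{\min}(\epsilon)=\inf\{S(y):v(T(y))=\epsilon,\ S(y)>b\}.$$
This is finite, and for some $c_1>0$ it satisfies
$$S_{\min}(\epsilon)\ge c_1\epsilon^{-1/(D+1)}.\tag{4.1}$$

*Step 2: approximate concavity.* Put $\epsilon_-=\frac89\epsilon$ and $\epsilon_+=\frac98\epsilon$. We claim that there is $c_2$, independent of $\epsilon$, with
$$S_{\min}(\epsilon)\ge\tfrac9{17}S_{\min}(\epsilon_-)+\tfrac8{17}S_{\min}(\epsilon_+)-c_2.\tag{4.2}$$

Fix once and for all a field $K$ as in §2 containing every $F_{\mathfrak p}$, such that the norms of $\mathcal O_K^\times$ lie in the open subgroups in (2). This is possible by local class field theory. Restriction to $G_K$ replaces the parameters by $\delta_{\mathfrak p,i}\circ N_{K/F_{\mathfrak p}}$, which satisfy (3.1).

Choose a rational $R>\epsilon_+\big(1+S_{\min}(\epsilon_-)+S_{\min}(\epsilon)+S_{\min}(\epsilon_+)\big)$. Consider the affinoid in $Y$ given by
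$$\epsilon_-\le v(T)\le\epsilon_+,\qquad 2(b+1)\epsilon\le v(u)\le R.$$
By (4.1), it consists of the points over this annulus with $S>b$ and $v(u)\le R$. None of them has $v(u)=2(b+1)\epsilon$. Applying (BC) to its components gives a finite surjective normal cover $Y'$ carrying a family $V$.

Only countably many points of $Y'$ have $\log(1+T)\in\mathbb Q$. At the other points the parameters are regular, since their Sen weights differ by non-integers. By (4) and (KPX)(b), for each $\mathfrak p$ the restriction of $V$ to $G_K$ is triangulated with these parameters outside a finite set $Z$.

The exterior power $\bigwedge^iV$ then has a triangulation whose first parameter is the product of the first $i$ parameters. The other parameters are the products over the other subsets of size $i$. Since the $m_j$ are strictly decreasing, Proposition 3.3 applies to $\bigwedge^iV$.

The functions $v(T)$ and $v(u)$ are locally constant, and $Y'$ has no isolated points. So we can choose $y_0\in Y'\setminus Z$ with $v(T(y_0))=\epsilon$ and $S(y_0)\le S_{\min}(\epsilon)+1$. Extend scalars to make $y_0$ rational.

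Apply Proposition 3.3 on $Y'\setminus Z$ for each $\mathfrak p$ and $i<n$. The resulting functions are bounded, so they extend across $Z$. By (3), a suitable product of their powers is a function $H\in\mathcal O(Y')$ such that, for some rational $t>0$,
$$H(y_0)=1,\qquad t\,v(H)\ge S-S(y_0)-c_3\quad\text{on }Y'.$$
The inequality extends to $Z$ by continuity. The constant $c_3$ is independent of $\epsilon$, $R$ and $y_0$.

Let $\ell$ be the affine function with $\ell(\epsilon_\pm)=\lfloor S_{\min}(\epsilon_\pm)\rfloor$, and put
$$\Phi=t\,v(H)-\ell(v(T)).$$
Up to a constant, $\Phi$ is a positive multiple of $v(H^aT^{a'})$ for integers $a>0$ and $a'$. By Lemma 4.1 it attains its minimum where $v(T)=\epsilon_\pm$ or $v(u)=R$. At such points $S\ge\ell(v(T))$, so $\Phi\ge-S(y_0)-c_3$. Evaluating at $y_0$ gives $\ell(\epsilon)\le S(y_0)+c_3$. Since $\epsilon=\frac9{17}\epsilon_-+\frac8{17}\epsilon_+$, this proves (4.2).

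*Step 3: the contradiction.* Put $s_j=S_{\min}((8/9)^j\epsilon_0)$ for a small $\epsilon_0$. Inequality (4.2) reads
$$9(s_{j+1}-s_j)\le8(s_j-s_{j-1})+17c_2.$$
So the differences $s_{j+1}-s_j$ are bounded above, and $s_j=O(j)$. By (4.1), $s_j$ grows exponentially. This is a contradiction. ∎

## 5. Proof of Theorem A(1)

### 5.1. Classical points

For $\mathfrak p\mid p$, identify the group at $\mathfrak p$ with $\mathrm{GL}_n(F_{\mathfrak p})$. Let $\kappa_{\mathfrak p,1},\dots,\kappa_{\mathfrak p,n}$ be the components of the weight. Let $U_{\mathfrak p,i}$ be the normalized operator attached to the diagonal matrix whose last $i$ entries are $\varpi_{\mathfrak p}$ and whose other entries are $1$. It is invertible on $\mathscr X$ [JN2, Lemma 3.4.1]. The usual parameters are
$$\delta_{\mathfrak p,i}=\delta^0_{\mathfrak p,i}\,\chi_{\rm cyc}^{1-i},\qquad
\delta^0_{\mathfrak p,i}|_{\mathcal O_{F_{\mathfrak p}}^\times}=\kappa_{\mathfrak p,n+1-i}^{-1},\qquad
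\delta^0_{\mathfrak p,i}(\varpi_{\mathfrak p})=U_{\mathfrak p,i}/U_{\mathfrak p,i-1}.$$
The controlling operator is a monomial in the $U_{\mathfrak p,i}$ with positive exponents for $i<n$, and $|U_{\mathfrak p,n}|=1$. So hypothesis (3) of Theorem 4.2 holds on $\mathscr X^{\rm rig}$.

We use two standard facts.

**Control** [Ha, Thms. 3.2.5 and 4.3.3]. Let $\lambda$ be dominant algebraic and $\chi$ of finite order. Below a positive slope bound, the points of weight $\lambda\chi$ are exactly the classical finite slope eigensystems of that weight. The bound depends only on $\lambda$ and tends to infinity with its distance from the walls.

**Galois representations** ([Sk] in case (H), [NT, §§1–2] in case (U), and class field theory for non-cuspidal classes in case (H)). A classical point $x$ has a semisimple Galois representation $\rho_x$ matching its spherical eigenvalues. Write
$$\delta_{\mathfrak p,i,x}=\psi_i\prod_\sigma\sigma^{-h_{i,\sigma}},$$
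with $\psi_i$ smooth, $\sigma$ running over the embeddings of $F_{\mathfrak p}$, and $h_{1,\sigma}<\dots<h_{n,\sigma}$. Then $\rho_x|_{G_{F_{\mathfrak p}}}$ is de Rham with Hodge–Tate weights $h_{i,\sigma}$. Its Weil–Deligne representation has semisimplification $\bigoplus\psi_i$.

Suppose the $v(\delta_{\mathfrak p,i,x}(p))$ are bounded and all gaps $h_{i+1,\sigma}-h_{i,\sigma}$ are sufficiently large. Then

$(*)$ *$\rho_x|_{G_{F_{\mathfrak p}}}$ is trianguline with regular parameters $(\delta_{\mathfrak p,i,x})_i$.*

This is the usual numerical non-criticality argument. The valuations $v(\psi_i(p))$ are far apart, so the parameters are regular and the Weil–Deligne representation is $\bigoplus\psi_i$. By [Be] there is a triangulation with parameters $\psi_i\prod_\sigma\sigma^{-h_{w_\sigma(i),\sigma}}$, for some permutations $w_\sigma$. If some $w_\sigma\ne1$, an initial product of these parameters has negative valuation at $p$. This is impossible for an étale $(\varphi,\Gamma)$-module.

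### 5.2. A slice of weight space

Fix $N\ge1$ with $a_N\ne0$ in $P_C$. We must show that $\deg(P_C\bmod\varpi)\ge N$.

A non-zero element of $\Lambda$ cannot vanish at all characters of finite order. So choose $\kappa_0\in W$ of finite order with $a_N(\kappa_0)\ne0$, and enlarge $E$ to contain its values.

Let $W'$ be the open polydisc of tuples $(\nu_1,\dots,\nu_{n-1})$ of characters of $(\mathcal O_F\otimes\mathbb Z_p)^\times/\text{torsion}$. Embed it in $W$ by
$$(\nu_i)\longmapsto\Big[(t_1,\dots,t_n)\mapsto\kappa_0(t)\prod_{i<n}\nu_i(t_i/t_{i+1})\Big].$$
Let $C'$ be the normalization of the union of the components of $C\times_WW'$ of dimension $\dim W'$. It is finite and surjective over the Fredholm hypersurface of $P_C|_{W'}$.

Call $x\in C'$ *generic* if no Sen weight of any $\delta_{\mathfrak p,i,x}/\delta_{\mathfrak p,j,x}$ with $i\ne j$ is an integer. These weights are nowhere locally constant. By Baire's theorem, generic points are Zariski dense in every affinoid open.

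**Lemma 5.1.** *The space $C'$ carries a Galois pseudocharacter interpolating the classical ones, and $(*)$ holds at every generic point.*

*Proof.* Work on one connected component. Its image is a Fredholm hypersurface over $W'$ [Co, Thm. 4.3.2], so its image in $W'$ is Zariski open and dense. It therefore has a point where the $\nu_i$ are algebraic.

Take a connected affinoid neighbourhood $U_0$ of this point that is finite and surjective over a small polydisc in $W'$. Slopes are bounded on $U_0$. The locally algebraic dominant weights far from the walls are Zariski dense in the polydisc. So classical points satisfying $(*)$ are Zariski dense in $U_0$, and hence in the component. Chenevier's interpolation result [Ch, Prop. 7.1.1] gives the pseudocharacter.

Call a connected affinoid open $U$ *good* if $(*)$ holds on a Zariski dense subset of $U$. Apply (BC) to a good $U$. By (KPX)(a), every fibre of the resulting family is trianguline with the expected parameters up to algebraic characters.

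This property passes to semisimplifications. Indeed, given $0\to V'\to V\to V''\to0$, intersect the triangulation with $D_{\rm rig}(V')$ and saturate its image in $D_{\rm rig}(V'')$. This triangulates $V'\oplus V''$, with the same ordered parameters up to algebraic characters.

By density and analyticity of the Sen polynomial, for each embedding the Sen weights of $\rho_x$ are those of the $\delta_{\mathfrak p,i,x}$. At a generic point these are distinct modulo $\mathbb Z$, so the algebraic characters are trivial. Thus $(*)$ holds at all generic points of a good $U$.

Consequently, every connected affinoid open meeting a good one is good. Since $U_0$ is good, connectedness completes the proof. ∎

### 5.3. Restricting to a disc

Map $\mathbb D$ to $W'$ by
$$\nu_i(z)=(1+T)^{i(n-i)\log N_{F/\mathbb Q}(z)}.$$
This comes from a homomorphism $\Lambda\to\mathcal O[[T]]$. Let $Q$ be the image of $P_C$. Since $T=0$ maps to $\kappa_0$, we have $\deg Q\ge N$.

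Let $Y$ be the reduced union of the one-dimensional components of $C'\times_{W'}\mathbb D$. It is finite and surjective over $\{Q=0\}$. Hypothesis (2) of Theorem 4.2 holds with $k_i=1-i$ and $m_i=n+1-2i$. Hypothesis (3) was checked above. Hypothesis (4) follows from Lemma 5.1.

It remains to check (1). Work over $\mathcal O[[T]]\langle\varpi/T\rangle[1/T]$ with its $T$-adic norm, normalized by $|T|=|\varpi|$. This norm is adapted to the weight in the sense of [JN1, §3.3].

The series $P$ is the Fredholm determinant of an operator on a finite sum of distribution modules $\mathcal D^r_\kappa$. This sum has an orthogonal basis indexed by finitely many copies of $\mathbb N^D$, where $D=[F:\mathbb Q]\,n(n-1)/2$. The vector of index $\beta$ has norm $r^{|\beta|}$. By [JN1, Cor. 3.3.10], the operator is bounded from the $r$-norm to the $r^{1/p}$-norm.

Hence, for a constant $c$, a principal minor with indices $\beta_1,\dots,\beta_M$ has norm at most $c^M r^{(1-1/p)\sum|\beta_i|}$. There are $O((1+t)^D)$ indices with $|\beta|\le t$. So, for $0<v(T)\le v(\varpi)$, the $M$-th coefficient of $P$ has valuation at least
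$$(c'M^{1+1/D}-c''M)\,v(T),$$
with constants $c'>0$ and $c''$.

If $M$ is the number of slopes at most $S\,v(T)$, this coefficient has valuation at most $MS\,v(T)$. Thus $c'M^{1/D}\le S+c''$. Since $Q$ divides the restriction of $P$, hypothesis (1) follows.

Theorem 4.2 now gives
$$\deg(P_C\bmod\varpi)\ge\deg(Q\bmod\varpi)=\deg Q\ge N.\qquad∎$$

## 6. Proofs of the remaining statements

### 6.1. Theorem A(2)

Choose any $\lambda_0\in W(E)$. Write the points of $W$ as $\lambda_0\nu$, with $\nu$ a character of $\mathbb Z_p^d$. Use the coordinates $T_i=\nu(e_i)-1$, for a basis $(e_i)$.

By part (1), some $\bar a_N\in k[[T_1,\dots,T_d]]$ with $N\ge1$ is non-zero. It remains non-zero under a substitution $T_i\mapsto T_1^{p^{l_i}}$ with $0\ll l_2\ll\dots\ll l_d$. After replacing $e_i$ by $e_i-p^{l_i}e_1$ for $i\geq 2$, we may therefore assume that $\bar a_N(T_1,0,\dots,0)\ne0$.

Let $w$ be the point $\varpi=T_2=\dots=T_d=0$, with residue field $k((T_1))$. The entire series $P_C(w,X)$ is non-constant. So it has a zero with $|X|\le|T_1|^{-b}$, for some positive integer $b$. For an integer $M$, put
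$$R'=\mathcal O[[T_1]]\langle\varpi/T_1^M\rangle[1/T_1],\qquad R=R'\langle T_2/T_1^M,\dots,T_d/T_1^M\rangle.$$
Then $\operatorname{Spa}R$ is a rational neighbourhood of $w$.

Since $P_C$ is entire over the polydisc of radius $|\varpi|$, its coefficients satisfy $a_j\in\mathfrak m_\Lambda^{c_j}$ with $c_j/j\to\infty$. So $P_C$ is entire over $R$. For $M$ large, it is distinguished in $R\langle T_1^bX\rangle$, of the same degree as at $w$. By Weierstrass preparation,
$$\mathscr Z=\operatorname{Spa}\big(R\langle T_1^bX\rangle/(P_C)\big)$$
is finite free of positive rank over $\operatorname{Spa}R$. In particular it is $p$-torsion free, so its characteristic zero points are Zariski dense.

The image of $\mathscr C$ in $\mathbb A^1_{\mathscr W}$ is Zariski closed [JN2, Cor. 2.1.6]. Its preimage in $\mathscr Z$ contains all characteristic zero points, so it is all of $\mathscr Z$. Hence $\mathscr C$ has a characteristic $p$ point.

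Finally, $\mathscr C$ is equidimensional [JN2, Thm. 2.4.5], and $p$ vanishes on no open subset of it [JN2, Lemma 2.3.6]. By Krull's principal ideal theorem, the locus $p=0$ has pure dimension $d-1$. ∎

### 6.2. Theorem B

In §6.1, take $\lambda_0$ to be a finite order twist of $\lambda$ lying in $W$. Shrink $h$ so that the control theorem applies. Let $\Sigma_0\subset\operatorname{Spa}R$ be the set of finite order $\nu$ with $b\,v(T_1(\nu))<h$. Every point of $\mathscr Z$ above $\Sigma_0$ comes from a point of $\Sigma$.

We claim that $\Sigma_0$ is Zariski dense in $\operatorname{Spa}R$. Suppose that $0\ne G\in R$ vanishes on it. Since $R$ is $\varpi$-adically separated, we may assume $\varpi\nmid G$.

For $(l_2,\dots,l_d)\in(p^M\mathbb Z_p)^{d-1}$, the substitution $T_i\mapsto(1+T_1)^{l_i}-1$ defines a map $R\to R'$. The image of $G$ vanishes whenever $1+T_1$ is a root of unity of large $p$-power order. Since $R'$ is a one-dimensional Noetherian domain, this image is zero.

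So $G\bmod\varpi$, an element of a Tate algebra over $k((T_1))$, vanishes on a product of infinite sets. It is therefore zero, a contradiction. This proves the claim.

Let $\mathscr D$ be the Zariski closure of $\Sigma$ in $\mathscr C$. Take its image in $\mathbb A^1_{\mathscr W}$, pull this back to $\mathscr Z$, and project to $\operatorname{Spa}R$. The result is Zariski closed and contains $\Sigma_0$, so it is all of $\operatorname{Spa}R$. Hence $\dim\mathscr D=d$, and $\mathscr D=\mathscr C$.

The interpolation statement now follows from [JN2, Thm. 3.2.1], applied with $\mathscr X^{cl}=\Sigma$. ∎

### 6.3. Corollary C

We follow the strategy of [JN2, §4.3], using Theorem B with $\lambda=0$. Take the eigenvariety data of [JN2, §3.4], whose base spaces parametrize the characters $(\delta_{\mathfrak p,i})$. Composition with the local norms defines $j$, and unramified base change defines $\sigma$. The operators at $p$ are functions on the base spaces.

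Since $\mathscr C$ is non-ordinary, the points of $\Sigma$ have slopes in $(0,h)$. Consider the eigensystems of parallel weight two that are non-cuspidal, or induced from a quadratic subextension of $F'/F$. They come from algebraic Hecke characters of finitely many infinity types, so they have only finitely many possible slopes. For $h$ small, none of them lies in $\Sigma$.

By [AC], each point of $\Sigma$ then has a cuspidal base change to $F'$, of bounded tame conductor. Composing its refinement with the norm gives a refinement of the base change, of slope $O(h)$. By the control theorem, for $h$ small these eigensystems occur in the eigenvariety for $F'$. Theorem B gives the morphism.

Let $\mathscr C'$ be an irreducible component containing the image. It is non-ordinary, and it has a characteristic $p$ point by Theorem A.

It also contains a cuspidal classical point of small slope. As in the proof of [JN2, Cor. 4.3.2], this point contributes to cohomology only in degrees $r_1+r_2,\dots,r_1+2r_2$, where $(r_1,r_2)$ is the signature of $F'$. So [JN2, Prop. 3.3.2] gives
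$$\dim\mathscr C'\ge\dim\mathscr W_{F'}-r_2\ge[F':\mathbb Q]+1.$$
The non-empty locus $p=0$ in $\mathscr C'$ therefore has dimension at least $[F':\mathbb Q]$. ∎
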